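\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\sspan}{\operatorname{span}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Measure rigidity for the toral cocycle]{Measure rigidity for the toral Kontsevich--Zorich cocycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the action of $\SL_2(\R)$ on the bundle of tori $H^1(S,\R)/H^1(S,\Z)$ over a stratum of translation surfaces of genus at least two. We prove that an ergodic measure for the upper triangular group which lies over the Masur--Veech measure is either Haar measure on the fibres or is carried by torsion points. It follows that, for every surface with dense orbit and every non-torsion class, the Teichm\"uller orbit equidistributes in the bundle in almost every direction. No Diophantine condition is required.
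\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a closed surface $S$ of genus at least two, and a connected component $\mathcal H$ of a stratum of unit area Abelian differentials $\omega$ on $S$. To avoid orbifold points, we work on a connected finite cover $M$ of $\mathcal H$, obtained by labelling the zeros and adding a level $3$ structure. Let $\nu$ be the Masur--Veech probability measure on $M$. It is invariant under $G=\SL_2(\R)$. Put
\[
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
\bar u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix}.
\]
We write $A,U,\bar U$ for these one-parameter groups, $P=AU$, and $r_\theta$ for the rotation by $\theta$.

Let $V\to M$ be the flat bundle with fibre $H^1(S,\R)$, and $V_\Z$ the bundle of integer lattices in it. Define
\[
\X=V/V_\Z,\qquad \pi:\X\to M.
\]
A point of $\X$ is a pair $q=(x,h)$, where $x$ is a translation surface and $h$ is a unitary character of its fundamental group. We call $q$ \emph{torsion} if $nh=0$ for some $n\ge1$. The group $G$ acts on $V$ and on $\X$ by parallel transport. The action on $\X$ is the \emph{toral Kontsevich--Zorich cocycle}.

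\begin{rem}
In genus one, the analogue of $\X$ is the space of affine unimodular lattices in $\R^2$. This space is homogeneous, and Ratner's theorem \cite{Ratner} applies to it; see \cite{ElkiesMcMullen,FSU}. In higher genus $\X$ is not homogeneous.
\end{rem}

The action on $\X$ governs the spectral theory of translation flows. By Veech's criterion, if $\alpha$ is an eigenvalue of the vertical flow, then the orbit of $(x,\alpha[\operatorname{Im}\omega])$ approaches the zero section. Excluding such behaviour is the main step in the weak mixing theorems of Avila and Forni \cite{AvilaForni} and of Arana-Herrera, Chaika and Forni \cite{ACF}. Forni \cite{Forni22} used $\X$ as the base of his twisted cocycle, which controls twisted ergodic integrals. These works keep orbits away from the zero section, but do not determine how the orbits are distributed. The natural volume on $\X$ is mixing, by Forni and Goldman \cite{ForniGoldman}, but this gives information only about almost every $h$.

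Rigidity theorems are known separately for the base and for the fibre. On $M$, Eskin and Mirzakhani \cite{EM} classified the $P$-invariant measures, and Eskin, Mirzakhani and Mohammadi \cite{EMM} the orbit closures. Chaika and Eskin \cite{CE} deduced that every surface is Birkhoff generic in almost every direction. For random walks with independent steps on a single torus, stationary measures were classified by Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and by Benoist and Quint \cite{BQ}. The matrices met along a horocycle arc are not independent, so the last two results do not apply to $\X$.

For bundles over $M$, Bonatti, Eskin and Wilkinson \cite{BEW} treated $P$-invariant measures on projective bundles, and Chaika and Khalil \cite{CK} studied expanding tori over Veech curves. Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} considered general smooth $G$-actions. Under expansion hypotheses, they showed that $P$-invariant measures are $G$-invariant, and described their stable and unstable conditional measures. To our knowledge, the problem of listing the invariant measures and orbit closures in $\X$ has remained open for every stratum, even for the full group $G$.

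In this paper we solve this problem for measures lying over $\nu$, and for orbits lying over dense orbits. Two consequences of the main results are as follows.

\begin{cor}\label{cor:measure}
There is exactly one $P$-invariant probability measure on $\X$ which projects to $\nu$ and gives no mass to torsion points.
\end{cor}

\begin{cor}\label{cor:closure}
Let $M'$ be the set of $x\in M$ with dense $G$-orbit. Every non-torsion point of $\pi^{-1}(M')$ has dense $P$-orbit in $\X$. Moreover, if $Y\subsetneq\X$ is closed and $P$-invariant, then $Y\cap\pi^{-1}(M')$ consists of torsion points of bounded order.
\end{cor}

\begin{rem}
By \cite{EMM}, the complement of $M'$ is a countable union of proper affine invariant submanifolds. We do not classify the measures lying over these submanifolds. The answer there has to be different: over a locus of torus covers, for instance, $\X$ contains invariant bundles of subtori.
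\end{rem}

\subsection{Key Ideas of the Paper}
The zero section repels orbits on average. We express this by a height function in the style of Eskin and Margulis \cite{EskinMargulis}. For tori such functions appear in \cite{BQ}, and for affine lattices in the work of Shi \cite{Shi} and Aggarwal \cite[\S8]{Aggarwal}. The rest of the proof depends on whether the fibre measures have atoms.

If there are no atoms, repulsion shows that the fibre measures have positive dimension. We let nearby points drift apart, as in \cite{BQ,EM}, and find a Lyapunov line along which the leafwise measures are non-trivial. We also prove that $P$ acts ergodically on the non-zero vectors of this line bundle, up to sign. The leafwise measures therefore have the same statistics at all scales, and Wiener's lemma shows that all non-trivial Fourier coefficients vanish. Averaging over scales is used in a similar way in Hochman's proof of Host's theorem \cite{Hochman}.

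If there are atoms, they form a measurable equivariant multisection. Repulsion shows that it is $G$-equivariant, and that its pairing with $\operatorname{Im}\omega$ depends only on $\operatorname{Im}\omega$. This produces a function on cohomology which is linear on many planes. A linearity test and the algebraic hull theorem of Eskin, Filip and Wright \cite{EFW} then force the multisection to be torsion.

\subsection{Structure of the Paper}
Section~\ref{sec:main} states the two main theorems, and Section~\ref{sec:notation} sets up notation and recalls the results we use. Section~\ref{sec:height} constructs the height functions, and Section~\ref{sec:norm} studies the growth of vectors in the top Lyapunov lines. Sections~\ref{sec:nonatomic} and~\ref{sec:atomic} treat the two kinds of fibre measures. The main theorems are proved in Sections~\ref{sec:finalI} and~\ref{sec:finalII}.

\section{Main Results}\label{sec:main}

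\subsection{Algebraic measures}
Let $m_\X$ be the probability measure on $\X$ which projects to $\nu$ and is Haar measure on each fibre. For $n\ge1$, the set
\[
\X[n]=\{(x,h):nh=0\}
\]
is a finite cover of $M$. A connected component $C$ of some $\X[n]$ is called a \emph{torsion component}, and $\nu_C$ denotes the normalised lift of $\nu$ to $C$. All these measures are $G$-invariant.

\subsection{Measure classification}

\begin{thm}\label{main1}
Let $\mu$ be an ergodic $P$-invariant probability measure on $\X$ with $\pi_*\mu=\nu$. Then either $\mu=m_\X$, or $\mu=\nu_C$ for a torsion component $C$. In particular, $\mu$ is $G$-invariant.
\end{thm}

\subsection{Equidistribution}

\begin{thm}\label{main2}
Let $q=(x,h)\in\X$, where $Gx$ is dense in $M$. Put $\mu_q=m_\X$ if $q$ is not torsion, and $\mu_q=\nu_C$ if $q$ lies in the torsion component $C$. Then for almost every $s\in\R$,
\[
\lim_{L\to\infty}\frac1L\int_0^L\varphi(a_tu_sq)\,dt=\int\varphi\,d\mu_q
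\qquad\text{for all }\varphi\in C_c(\X).
\]
The same holds with $r_\theta$ in place of $u_s$, for almost every $\theta$.
\end{thm}

\begin{rem}
The group $U$ fixes $\operatorname{Im}\omega$. Taking $h=\alpha[\operatorname{Im}\omega]$, Theorem~\ref{main2} gives the distribution of the orbit which appears in Veech's criterion and in \cite{Forni22}, for every prescribed frequency $\alpha$ and almost every surface $u_sx$.
\end{rem}

\section{Notation}\label{sec:notation}

\subsection{The base}
The measure $\nu$ is $A$-ergodic \cite{Masur,Veech}, and hence $U$-ergodic by Moore's theorem. The same holds on every connected finite cover of $M$, since the Hopf argument applies there unchanged.

For a point $q$ of $\X$ or of $M$, let $m_{L,q}$ be the law of $a_tu_sq$ when $(t,s)$ is uniform in $[0,L]\times[0,1]$. By the theorems of Birkhoff and Fubini, every measurable $B\subset M$ satisfies
\begin{equation}\label{eq:birk}
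m_{L,x}(B)\longrightarrow\nu(B)\qquad\text{for almost every }x.
\end{equation}
For individual surfaces we need the following result.

\begin{thm}[{\cite[Thm.~1.1]{CE}}]\label{thm:CE}
If $x\in\mathcal H$ has dense $G$-orbit, then for almost every $\theta$ the orbit $(a_tr_\theta x)_{t\ge0}$ equidistributes to the Masur--Veech measure.
\end{thm}

We often use \emph{continuity in measure}: if $f$ is a measurable section of a bundle over $M$ on which $G$ acts continuously, then $g^{-1}f(gx)\to f(x)$ in measure as $g\to1$. This follows from Lusin's theorem.

\subsection{Cohomology bundles}
Let $\langle\cdot,\cdot\rangle$ be the intersection form on $V$, and $\|\cdot\|$ the Hodge norm. For $q=(x,h)$, let $|q|$ be the least norm of a lift of $h$ to $V_x$. By \cite[\S2]{Forni02},
\begin{equation}\label{eq:lip}
\|gv\|\le\|g\|\,\|v\|,\qquad\text{and hence}\qquad \|g\|^{-1}|q|\le|gq|\le\|g\|\,|q|.
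\end{equation}
Here $\|a_t\|=e^{|t|}$, and $\|u_s\|\le2$ for $|s|\le1$.

There is a $G$-invariant splitting $V=V_1\oplus V_2$, orthogonal for both the norm and the form, where $V_1=\sspan(\operatorname{Re}\omega,\operatorname{Im}\omega)$ is the tautological plane. We write $v=v_1+v_2$ accordingly. In the orthonormal basis $\operatorname{Re}\omega,\operatorname{Im}\omega$ of $V_1$, the action is
\begin{equation}\label{eq:taut}
a_tu_s(b_1,b_2)=\big(e^{-t}b_1,\ e^t(b_2-sb_1)\big).
\end{equation}

Let $W$ be the bundle with fibre $H^1(S,\Sigma;\R)$, where $\Sigma$ is the set of zeros, and let $\pr:W\to V$ be the natural map. The bundle $\ker\pr$ is trivial. We give $W$ the continuous norm of \cite{AGY}, which also satisfies $\|gv\|\le\|g\|\|v\|$. Period coordinates identify the space of surfaces of arbitrary area locally with $W\times W$.

\begin{thm}[\cite{Forni02,AV}]\label{thm:exponents}
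The Lyapunov exponents of $A$ on $V_2$ with respect to $\nu$ are simple and non-zero. The largest one, denoted by $\lambda$, satisfies $0<\lambda<1$.
\end{thm}

The exponents on $\pr^{-1}(V_2)$ are those on $V_2$ together with zeros.

\begin{thm}[{\cite[Thm.~1.2]{EFW}}]\label{thm:EFW}
The algebraic hull of the $G$-action on $W$ is the group of all automorphisms which fix $\ker\pr$ pointwise and preserve the intersection form and the tautological plane.
\end{thm}

This group is $(\mathrm{Sp}(V_1)\times\mathrm{Sp}(V_2))\ltimes\mathrm{Hom}(V_2,\ker\pr)$. It is Zariski connected, so passing to a finite cover does not change it. It acts irreducibly on $V_2$, and since $V_2\neq0$ it fixes no non-zero element of $W^*$. Consequently:
\begin{itemize}
\item[(H1)] $V_2$ has no measurable $G$-invariant subbundle other than $0$ and $V_2$;
\item[(H2)] a measurable $G$-equivariant family of finite subsets of $W^*$ is almost everywhere contained in $\{0\}$.
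\end{itemize}

\subsection{Lyapunov lines}
Put $e_1(x)=[\operatorname{Im}\omega]$ and $E_1(x)=\R e_1(x)$. Define
\begin{align*}
E_2(x)&=\{v\in V_2(x):\textstyle\limsup_{t\to\infty}t^{-1}\log\|a_{-t}v\|\le-\lambda\},\\
Z(x)&=\{v\in V_2(x):\textstyle\limsup_{t\to\infty}t^{-1}\log\|a_tv\|<\lambda\}.
\end{align*}
The bundles $E_1,E_2$ are $P$-equivariant, and $Z$ is $A\bar U$-equivariant. At Oseledets regular points, $E_2(x)$ is a line and $V_2(x)=E_2(x)\oplus Z(x)$. At such points choose $e_2(x)\in E_2(x)$ measurably, of length one for the Lyapunov norm $\int_\R e^{-\lambda t-\lambda|t|/2}\|a_tv\|\,dt$. Define cocycles $\sigma_i$ on $P\times M$ by
\[
p\,e_i(x)=\pm e^{\sigma_i(p,x)}e_i(px),\qquad\text{and put}\quad\beta(t,x)=\sigma_2(a_t,x).
\]
Then $\sigma_1(a_tu_s,x)=t$. Also $\beta(t,x)/t\to\lambda$ for almost every $x$, and
\begin{equation}\label{eq:beta}
\tfrac12\lambda(t'-t)\le\beta(t',x)-\beta(t,x)\le\tfrac32\lambda(t'-t)\qquad(t\le t').
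\end{equation}

The next lemma is a version of a classical argument of Furstenberg; compare \cite{BEW,CE}.

\begin{lem}\label{lem:nondeg}
The following hold for almost every $x$.
\begin{enumerate}
\item[(a)] For every proper subspace $Y\subset V_2(x)$, the set $S(Y)=\{s:E_2(\bar u_sx)\subset\bar u_sY\}$ is null.
\item[(b)] For every non-zero $v\in V_2(x)$, the set $\{s:u_sv\in Z(u_sx)\}$ is null.
\end{enumerate}
\end{lem}

\begin{proof}
Call a subspace $Y\subset V_2(x)$ minimal if $S(Y)$ has positive measure and $Y$ has the least possible dimension. Distinct minimal subspaces have almost disjoint sets $S(Y)$, so there are countably many of them. The set of $x$ for which $E_2(x)$ lies in exactly one minimal subspace $Y(x)$ is $A$-invariant, and has positive measure by Fubini's theorem. Hence it is conull.

Along almost every $\bar U$-orbit, $Y(\cdot)$ takes countably many values. By Lebesgue's density theorem, the proportion of $s\in[0,\delta]$ with $Y(\bar u_sx)=\bar u_sY(x)$ tends to $1$ as $\delta\to0$, for almost every $x$. By $A$-equivariance, the $\nu$-average of this proportion does not depend on $\delta$. So the proportion equals $1$, and $S(Y(x))$ is conull.

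The line $g^{-1}E_2(gx)$ depends only on $Pg$. Thus $Y(x)$ is the smallest subspace containing this line for almost every $g\in G$. This description is $G$-equivariant, so $Y(x)=V_2(x)$ by (H1). This proves (a). For (b), apply the same argument to the annihilator of $Z$ in $V_2^*$, with $U$ and $\bar U$ exchanged.
\end{proof}

\section{Height Function}\label{sec:height}

\begin{lem}\label{lem:expand}
Let $\delta>0$. For every large $T$ there is a relatively compact open set $\Omega\subset M$ with $\nu(\Omega)>1-\delta$ such that
\[
\int_0^1\log\frac{\|a_Tu_sv\|}{\|v\|}\,ds\ge\frac{\lambda T}2+1\qquad(x\in\Omega,\ v\in V_x\setminus\{0\}).
\]
\end{lem}

\begin{proof}
Let $\varphi_T(x)$ be the infimum over $v$ of the integral, divided by $T$. This is a continuous function, so it suffices to show that $\liminf_T\varphi_T\ge\lambda$ almost everywhere.

Fix a typical $x$. Let $T_n\to\infty$, and let $v^{(n)}\to v$ be unit vectors in $V_x$. If $v_2\ne0$, then for almost every $s$ the point $u_sx$ is regular and $u_sv_2\notin Z(u_sx)$, by Lemma~\ref{lem:nondeg}(b). For such $s$,
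\[
\liminf_n T_n^{-1}\log\|a_{T_n}u_sv^{(n)}\|\ge\lambda .
\]
If $v_1\ne0$, the same bound holds for all but one $s$, by \eqref{eq:taut}. Now apply Fatou's lemma, using \eqref{eq:lip}.
\end{proof}

A vector in an affine lattice is the shortest one as soon as its length is less than half the minimum of the underlying lattice. This is the observation behind the contraction inequality of \cite[\S8]{Aggarwal}. Since $\Omega$ is relatively compact, it gives $\varepsilon_0=\varepsilon_0(\Omega,T)\in(0,1)$ with the following property. If $\pi q\in\Omega$, $|q|\le\varepsilon_0$, and $v$ is a shortest lift of $q$, then
\begin{equation}\label{eq:lift}
|a_tu_sq|=\|a_tu_sv\|\qquad(0\le t\le T,\ 0\le s\le1).
\end{equation}

\begin{prop}\label{prop:drift}
Let $\delta>0$, and let $T\ge1$ and $\Omega$ be as in Lemma~\ref{lem:expand}. There are $\varepsilon>0$ and a function $\Phi$ on $\X\setminus\X[1]$ with
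\[
0\le\Phi(q)\le\log^+(1/|q|),\qquad|\Phi(gq)-\Phi(q)|\le\log\|g\|,
\]
such that $\psi=(\Phi\circ a_T-\Phi)/T$ satisfies
\begin{equation}\label{eq:drift}
\int_0^1\psi(u_sq)\,ds\le-\frac\lambda2\,1_{\{|q|<\varepsilon\}}+2\cdot1_{\{\pi q\notin\Omega\}}+\delta .
\end{equation}
\end{prop}

\begin{proof}
Put $r_0=\log(1/\varepsilon_0)+2T$, $r_1=r_0+2T/\delta$ and $\varepsilon=e^{-r_1}$. Let $\chi$ vanish on $(-\infty,r_0]$, with $\chi'$ increasing linearly from $0$ to $1$ on $[r_0,r_1]$ and equal to $1$ afterwards. Define $\Phi(q)=\chi(-\log|q|)$. The two bounds on $\Phi$ follow from \eqref{eq:lip}.

Since $|\psi|\le1$, inequality \eqref{eq:drift} holds when $\pi q\notin\Omega$. If $|q|>\varepsilon_0$, it holds because $\psi(u_sq)=0$. In the remaining case we use \eqref{eq:lift}. As $\chi'$ varies by at most $\delta$ over a distance $2T$,
\[
\psi(u_sq)\le-\frac{\chi'(-\log|q|)}T\log\frac{\|a_Tu_sv\|}{\|u_sv\|}+\delta .
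\]
Integrate over $s$, and use Lemma~\ref{lem:expand} together with $\|u_sv\|\le2\|v\|$.
\end{proof}

\begin{cor}\label{cor:repel}
For every $N\ge1$ there are $\delta,\varepsilon,c>0$ and a set $\Omega$ with $\nu(\Omega)>1-\delta$ such that, for all large $L$ and all $q=(x,h)\in\X$,
\[
m_{L,x}(\Omega^c)\le2\delta\quad\text{and}\quad m_{L,q}\{|\cdot|<\varepsilon\}\ge\frac1{2N}
\qquad\Longrightarrow\qquad|q|\le e^{-cL}.
\]
\end{cor}

\begin{proof}
We may assume $|q|>0$. Take $\delta=\lambda/(40N)$ in Proposition~\ref{prop:drift}. The integral of $\psi$ along an $A$-orbit telescopes and $\Phi\ge0$, so $\int\psi\,dm_{L,q}\ge-(\Phi(q)+T+1)/L$. Since $u_{s'}a_tu_s=a_tu_{s+e^{-2t}s'}$, replacing $\psi$ by $\psi\circ u_{s'}$ with $s'\in[0,1]$ changes this integral by at most $1/L$. Integrating \eqref{eq:drift} against $m_{L,q}$ now gives
\[
\frac{\Phi(q)+T+2}L\ge\frac\lambda{4N}-5\delta=\frac\lambda{8N}.
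\]
So we can take $c=\lambda/(16N)$.
\end{proof}

\begin{prop}\label{prop:energy}
There is $\alpha>0$ with the following property. Let $\mu=\int\mu_x\,d\nu(x)$ be a $P$-invariant probability measure on $\X$ with $\mu(\X[1])=0$. Then $\int|q|^{-\alpha}\,d\mu_x(q)<\infty$ for almost every $x$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:expand} with $\delta=\lambda/48$, choosing $T\ge1$ so that $n=e^{2T}$ is an integer. Let $g_j=a_Tu_{j/n}$ for $0\le j<n$. For $s\in[j/n,(j+1)/n]$ we have $a_Tu_s=u_{s'}g_j$ with $s'\in[0,1]$. So, over $\Omega$, the numbers $\log(\|g_jv\|/\|v\|)$ have mean at least $\lambda T/2$. They lie in $[-2T,2T]$.

Put $\alpha=\lambda/(16T)$ and $f(q)=|q|^{-\alpha}$. If $\pi q\in\Omega$, let $Y(q,j)=(\|g_jv\|/\|v\|)^{-\alpha}$, where $v$ is a measurably chosen shortest lift of $q$. Otherwise let $Y(q,j)=e^{2\alpha T}$. By \eqref{eq:lip}, \eqref{eq:lift} and the inequality $e^y\le1+y+y^2$ for $|y|\le1$, there is a constant $b$ such that
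\[
f(g_jq)\le Y(q,j)f(q)+b,\qquad
\frac1n\sum_jY(q,j)\le c(\pi q),
\]
where $c(x)=\exp\big(\alpha T(3\cdot1_{\Omega^c}(x)-\lambda/4)\big)$.

Let $q_0$ have law $\mu$, and put $q_{k+1}=g_{j_k}q_k$ with independent uniform digits $j_k$. Write $x_k=\pi q_k$ and $Y_k=Y(q_k,j_k)$. Then
\[
f(q_K)\le f(q_0)\prod_{0\le k<K}Y_k+b\sum_{i=1}^K\ \prod_{i\le k<K}Y_k .
\]
Let $B_K$ be the event that, for every $i<K$, at most $\lambda(K-i)/24$ of the points $x_i,\dots,x_{K-1}$ lie outside $\Omega$. By the maximal ergodic theorem, $\Prob(B_K)\ge1/2$. On $B_K$ we have $\prod_{i\le k<K}c(x_k)\le\rho^{K-i}$, where $\rho=e^{-\alpha T\lambda/8}$. The products $\prod_{i\le k<K}Y_k/c(x_k)$ have conditional expectation at most $1$ given $q_0$. Hence, for every $R>0$,
\begin{equation}\label{eq:trunc}
\Ex\big[1_{B_K}\min(f(q_K),R)\big]\le\int\min(\rho^Kf,R)\,d\mu+\frac b{1-\rho}.
\end{equation}

Each $g_j$ preserves $\mu$, so $q_K$ has law $\mu$ and is independent of the digits. The event $B_K$ is determined by $x_K$ and the digits. Thus the left side of \eqref{eq:trunc} equals $\int p_K(\pi q)\min(f(q),R)\,d\mu(q)$, where $p_K(x)=\Prob(B_K\mid x_K=x)$. The functions $p_K$ decrease to a function $p_\infty$ with $\int p_\infty\,d\nu\ge1/2$. Letting $K\to\infty$ and then $R\to\infty$, we find that $\int f\,d\mu_x<\infty$ almost everywhere on $\{p_\infty>0\}$. Finiteness of this integral is an $A$-invariant property, so it holds almost everywhere.
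\end{proof}

\section{The Norm Cocycle}\label{sec:norm}

We identify $(E_i\setminus0)/\pm1$ with $M\times\R$ through $(x,r)\mapsto\pm e^re_i(x)$. The action of $P$ becomes $p(x,r)=(px,r+\sigma_i(p,x))$, and it preserves $\nu\times\Leb$. Our first result uses the classical idea that cross-ratios of boundary points give periods of a norm cocycle.

\begin{prop}\label{prop:ergodic}
For $i=1,2$, the action of $P$ on $(E_i\setminus0)/\pm1$ is ergodic.
\end{prop}

\begin{proof}
Let $f:M\times\R\to[0,1]$ be invariant. If $i=1$, then $f$ depends only on $r$, by ergodicity of $U$. It is then constant by $A$-invariance.

Let $i=2$. After convolving in $r$, we may assume that $f$ is uniformly Lipschitz in $r$. Let $\Gamma$ be the closed group of all $\gamma\in\R$ such that $f(x,\cdot+\gamma)=f(x,\cdot)$ for almost every $x$. If $\Gamma=\R$, then $f$ is constant. Suppose instead that $\Gamma$ is countable. For non-zero $w,w'\in E_2$, possibly in different fibres, put
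\[
\Delta_R(w,w')=\frac1R\int_0^R|f(e^{-r}w)-f(e^{-r}w')|\,dr .
\]
Multiplying $w$ and $w'$ by the same number changes this by $O(1/R)$. Substituting $r=\beta(t,x)$ and using $A$-invariance, we get
\begin{equation}\label{eq:subst}
\Delta_R(e_2(x),w')=\frac1R\int_0^{t_R}\big|f(e_2(a_tx))-f(e^{-\beta(t,x)}a_tw')\big|\,\partial_t\beta(t,x)\,dt .
\end{equation}
Here $\beta(t_R,x)=R$. By \eqref{eq:beta}, both $t_R/R$ and $\partial_t\beta$ lie between positive constants.

\medskip\noindent{\bf Observation 1.} For almost every $x$ and every $\gamma\notin\Gamma$, we have $\liminf_R\Delta_R(e_2(x),e^\gamma e_2(x))>0$.

Indeed, apply Birkhoff's theorem to \eqref{eq:subst} for rational $\gamma$, and extend to all $\gamma$ by the Lipschitz property. The lower limit is at least a positive multiple of $\int|f(y,0)-f(y,\gamma)|\,d\nu$. If this integral vanishes, then $\gamma\in\Gamma$, because $f$ is $A$-invariant and $\beta(\cdot,x)$ is onto.

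\medskip\noindent{\bf Observation 2.} Let $w(x,b)$ be the projection of $\bar u_be_2(x)$ to $E_2(\bar u_bx)$ along $Z(\bar u_bx)$. For each $b$, we have $\Delta_R(e_2(x),w(x,b))\to0$ in measure.

Indeed, $e^{-\beta(t,x)}a_tw(x,b)=\pm w(a_tx,e^{-2t}b)$. By continuity in measure, $f(w(y,b'))\to f(e_2(y))$ in $L^1(\nu)$ as $b'\to0$. So the integrand in \eqref{eq:subst} tends to $0$ in $L^1(\nu)$ as $t\to\infty$.

\medskip
For $b,s\in(0,1)$, consider the four points
\[
x,\qquad x'=\bar u_bx,\qquad u_sx',\qquad \bar u_{-b/(1+sb)}u_sx'=px .
\]
A matrix computation shows that $p\in P$. Identify the four fibres by these group elements. Let $w=e_2(x)$ and $w'=w(x,b)$, so that $w'\in E_2(x')=E_2(u_sx')$. Let $cw$ be the projection of $w'$ to $E_2(px)=E_2(x)$ along $Z(px)=Z(u_sx')$.

Applying Observation 2 twice, together with the $P$-invariance of $f$, we see that $\Delta_R(w,cw)\to0$ in measure. By Observation 1, $\log|c|\in\Gamma$ almost everywhere. So for almost every $(x,b)$ and almost every $s$, the hyperplane $Z(u_sx')$ contains one of the countably many vectors $w'\pm e^\gamma w$, $\gamma\in\Gamma$. These vectors do not depend on $s$, and they are non-zero by Lemma~\ref{lem:nondeg}(a). This contradicts Lemma~\ref{lem:nondeg}(b) at $x'$.
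\end{proof}

\begin{lem}\label{lem:noL2}
There is no non-zero $U$-invariant function in $L^2((E_2\setminus0)/\pm1)$.
\end{lem}

\begin{proof}
Suppose $f$ is such a function. The mass of $|f(x,r)|^2dr$ is a positive constant, by ergodicity of $U$. Let $r(x)$ be the least median of this measure, and put $w(x)=e^{r(x)}e_2(x)$. Then $u_sw(x)=\pm w(u_sx)$.

By ergodicity of $U$, a section with this property is unique up to signs and a constant factor. Since $A$ normalises $U$, we get $a_tw(x)=\pm e^{\kappa t}w(a_tx)$ for some $\kappa$. Recurrence shows that $\kappa=\lambda$.

Let $k=r_{\pi/2}$. As $ka_t=a_{-t}k$, the function $|\langle w(x),k^{-1}w(kx)\rangle|$ is $A$-invariant, so it equals a constant $c$. For $s>0$ we have $\bar u_s=u_{1/s}\,a_{-\log s}\,k\,u_{1/s}$. Writing $w_s=\bar u_{-s}w(\bar u_sx)$, we obtain $|\langle w_0,w_s\rangle|=cs^\lambda$. Hence, for almost every $x$,
\[
\langle w_s,w_{s'}\rangle^2=c^2|s-s'|^{2\lambda}\qquad\text{for almost all }(s,s').
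\]
By Lemma~\ref{lem:nondeg}(a), $c\ne0$. The left side is a kernel of finite rank. So the functions $|s-\cdot\,|^{2\lambda}$, for $s$ in a conull set, span a finite-dimensional space. But they are linearly independent: since $0<2\lambda<2$, each of them fails to be $C^2$ exactly at the point $s$. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:spread}
Let $x$ have law $\nu$, and let $s_0,s_1$ be uniform in $[0,1]$, all independent. For every $D>0$,
\[
\Prob\big(|\beta(t,u_{s_1}x)-\beta(t,u_{s_0}x)|\le D\big)\longrightarrow0\qquad(t\to\infty).
\]
\end{cor}

\begin{proof}
Put $s=s_1-s_0$ and $y=a_tu_{s_0}x$. The law of $(y,s)$ is at most $\nu\times\Leb|_{[-1,1]}$. By the cocycle identity, the difference in the statement equals $\sigma_2(u_{e^{2t}s},y)-\sigma_2(u_s,u_{s_0}x)$, and the last term does not depend on $t$. So it suffices to show that, for every $D'>0$,
\[
\int_{-1}^1\nu\{y:|\sigma_2(u_{e^{2t}s},y)|\le D'\}\,ds\longrightarrow0 .
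\]
If $f$ is the indicator of $M\times[-D',D']$, the integrand is at most $(f\circ u_{e^{2t}s},f)_{L^2}/D'$. The claim follows from the mean ergodic theorem and Lemma~\ref{lem:noL2}.
\end{proof}

\section{Non-atomic Fibres}\label{sec:nonatomic}

In this section $\mu=\int\mu_x\,d\nu(x)$ is as in Theorem~\ref{main1}, and almost every $\mu_x$ has no atoms. Apply Proposition~\ref{prop:energy} to the law of $(x,h-h')$, where $h,h'$ are independent with law $\mu_x$. It follows that for $\mu$-almost every $(x,h)$,
\begin{equation}\label{eq:frostman}
\mu_x(B(h,r))\le C(x,h)\,r^\alpha\qquad(r>0).
\end{equation}

\begin{prop}\label{prop:pair}
For every $\mu$-conull Borel set $Y\subset\X$ there are $i\in\{1,2\}$, $q\in Y$ and a non-zero $w\in E_i(\pi q)$ with $q+w\in Y$.
\end{prop}

\begin{proof}
{\bf Step 1: a random pair.} Let $J$ be large. Choose independently $(x,h)$ with law $\mu$, numbers $s_0,s_1$ uniform in $[0,1]$, and $t$ uniform in $[0,J]$. Put $\beta_j(t)=\beta(t,u_{s_j}x)$ and
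\[
B_t=\{v\in V_x:\|v_1\|\le e^{-t},\ \|v_2\|\le e^{-\beta_0(t)}\}.
\]
By \eqref{eq:beta}, $B_{t+1}\subset B_t\subset e^2B_{t+1}$. Let $\tilde\mu_x$ be the periodic lift of $\mu_x$ to $V_x$, and put $\rho_t=\tilde\mu_x(h+B_t)$. Choose $v\in B_t$, independently of $s_1$, so that $h+v$ is distributed according to the normalised restriction of $\tilde\mu_x$ to $h+B_t$.

There is a constant $C_0\ge1$, depending only on the genus, such that
\[
\int_{z+B_t}\frac{d\tilde\mu_x(z')}{\tilde\mu_x(z'+B_{t+1})}\le C_0\qquad(z\in V_x).
\]
Indeed, $z+B_t$ is covered by boundedly many translates of $\frac12B_{t+1}$, and each contributes at most $1$. By Fubini's theorem and the symmetry of $B_t$, this has two consequences:
\begin{equation}\label{eq:cover}
\text{given $(x,s_0,t)$, the law of $h+v$ is at most $C_0\mu_x$};\qquad \Ex[\rho_t/\rho_{t+1}]\le C_0 .
\end{equation}

Let $X=\log(\rho_t/\rho_{t+1})\ge0$. Its average over $t$ is at least $J^{-1}\log(\rho_1/\rho_J)$. By \eqref{eq:frostman} and \eqref{eq:beta}, the lower limit of this quantity as $J\to\infty$ is at least $\alpha\lambda/2$. Fatou's lemma gives $\Ex X\ge\alpha\lambda/3$ for large $J$, while $\Ex X^2\le2C_0$ by \eqref{eq:cover}. By the Paley--Zygmund inequality,
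\[
\Prob(v\notin B_{t+1})=\Ex(1-e^{-X})\ge2c,
\]
with $c>0$ independent of $J$. So there is $i\in\{1,2\}$ such that $\Prob(A_i)\ge c$ along a sequence $J\to\infty$, where
\[
A_1=\{\|v_1\|\ge e^{-t-2}\},\qquad A_2=\{\|v_2\|\ge e^{-\beta_0(t)-2}\}.
\]
We fix this $i$ and this sequence.

\medskip\noindent
{\bf Step 2: making the $i$-th component grow first.} Given $(x,t)$, the variables $\beta_0(t)$ and $\beta_1(t)$ are independent with the same law. So the conditional probability of $\{\beta_1(t)\le\beta_0(t)\}$, given all variables except $s_1$, exceeds $c/2$ outside an event of probability at most $c/2$. The same holds for the reverse inequality. Hence each of these two events meets $A_i$ in probability at least $c^2/4$. Put
\[
A_1'=A_1\cap\{\beta_1(t)\le\beta_0(t)-D\},\qquad A_2'=A_2\cap\{\beta_1(t)\ge\beta_0(t)+D\}.
\]
By Corollary~\ref{cor:spread}, $\Prob(A_i')\ge c^2/5$ for every $D$, once $J$ is large enough.

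If $i=1$, put $t'=t$. If $i=2$, define $t'$ by $\beta_1(t')=\beta_0(t)$; then $t'\le t-D/2$ on $A_2'$. In both cases $t\mapsto t'$ is $3$-bi-Lipschitz, by \eqref{eq:beta}. Define
\[
q=a_{t'}u_{s_1}(x,h),\qquad y=\pi q,\qquad w=a_{t'}u_{s_1}v .
\]
Change variables from $t$ to $t'$, and use \eqref{eq:cover} and the $P$-invariance of $\mu$. This shows that, restricted to $A_i'$, the laws of $q$ and of $q+w$ are at most $3C_0\mu$. Choose a compact set $K\subset Y$ on which $e_2\circ\pi$ is continuous, with $\mu(K)>1-c^2/(60C_0)$. Then
\begin{equation}\label{eq:inK}
\Prob(A_i'\cap\{q\in K,\ q+w\in K\})\ge c^2/10 .
\end{equation}

\medskip\noindent
{\bf Step 3: the limit.} The vectors $\hat v_1=e^tv_1$ and $\hat v_2=e^{\beta_0(t)}v_2$ have norm at most $1$. Write $u_{s_1}\hat v_j=\ell_je_j(u_{s_1}x)+z_j$, where $z_1$ is a multiple of $\operatorname{Re}\omega$ and $z_2\in Z(u_{s_1}x)$. Then
\begin{align*}
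w_1&=e^{t'-t}\big(\ell_1e_1(y)+e^{-t'}a_{t'}z_1\big),\\
w_2&=e^{\beta_1(t')-\beta_0(t)}\big(\pm\ell_2e_2(y)+e^{-\beta_1(t')}a_{t'}z_2\big).
\end{align*}
On $A_i'$, the prefactor of $w_i$ is $1$ and the other prefactor is at most $e^{-D/2}$. The quantities $|\ell_j|$ and $\|z_j\|$ are bounded by a finite function of $u_{s_1}x$. Since $t'\ge t/3$, the two terms involving $z_j$ tend to $0$ in probability as $J\to\infty$.

Moreover, $1/|\ell_i|$ is bounded in probability on $A_i$, uniformly in $J$. To see this, fix a typical $x$. For each unit vector $v'\in V_i(x)$, the $e_i$-coefficient of $u_sv'$ is non-zero for almost every $s$, by \eqref{eq:taut} or Lemma~\ref{lem:nondeg}(b). By compactness of the sphere, the measure of the set of $s\in[0,1]$ where this coefficient is smaller than $\tau$ in absolute value tends to $0$ with $\tau$, uniformly in $v'$. This applies to $\hat v_i$, which is independent of $s_1$ and has norm at least $e^{-2}$ on $A_i$.

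Now let $J\to\infty$ and then $D\to\infty$. By \eqref{eq:inK}, there are points $q_n,q_n+w^{(n)}\in K$ and numbers $\ell^{(n)}$ in a fixed compact subset of $\R\setminus\{0\}$ such that $\|w^{(n)}-\ell^{(n)}e_i(\pi q_n)\|\to0$. A convergent subsequence gives the required pair.
\end{proof}

\begin{prop}\label{prop:haar}
We have $\mu=m_\X$.
\end{prop}

\begin{proof}
For almost every $x$, the line $E_i(x)$ contains no non-zero lattice vector, because it is contracted by $a_{-t}$ and $a_{-t}x$ is recurrent. So the flow $q\mapsto q+re_i(\pi q)$ is almost everywhere free. Let $m^i_q$ be the leafwise measures of $\mu$ for this flow; see \cite[\S4]{BQ} or \cite[\S6]{EL}. They are Radon measures on $\R$, defined up to scalars, and their restrictions give the conditional measures on orbit segments. For $q$ and $q+re_i(\pi q)$ in a suitable conull set, the two leafwise measures differ by the translation by $r$.

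By Proposition~\ref{prop:pair}, there is therefore an $i$ such that, with positive probability, $m^i_q$ is not concentrated at $0$. By ergodicity this holds almost everywhere. We claim that $m_q^i(\{0\})=0$ almost everywhere. The function $m^i_q(\{0\})/m^i_q([-1,1])$ is non-decreasing along $A$-orbits, because $A$ expands $E_i$. It is thus $A$-invariant. If it were positive, $m^i_q([-R,R])$ would not depend on $R$, and $m_q^i$ would be concentrated at $0$. This proves the claim.

Let $w\in E_i(x)$ be non-zero. Choose $(h,r)$ with law $\mu_x\times\Leb|_{[0,1]}$, and let $(h',r')$ be a conditionally independent copy of $(h,r)$ given $h+rw$. Let $\mathcal D_w$ be the law of $r'-r$. It is symmetric and depends measurably on $w$. It is $P$-invariant as a function of $w$, and the substitution $r\mapsto1-r$ shows that $\mathcal D_{-w}=\mathcal D_w$. By Proposition~\ref{prop:ergodic}, $\mathcal D_w$ equals a fixed measure $\mathcal D$ for almost every $w$. Given $(h,r)$, the law of $r-r'$ is the normalised restriction to $[r-1,r]$ of a rescaled copy of $m^i_{(x,h)}$. Hence $\mathcal D(\{0\})=0$.

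For almost every $x$, every non-zero $k\in V_\Z$ satisfies $\langle k,e_i(x)\rangle\neq0$. For $i=1$ this is clear in period coordinates. For $i=2$, note that $k\notin V_1(x)$ almost everywhere, since the genus is at least two. So $k^\perp\cap V_2(x)$ is a proper subspace, and Lemma~\ref{lem:nondeg}(a) applies.

Since $h-h'=(r'-r)w$, conditional independence and the Cauchy--Schwarz inequality give
\[
\Big|\int e^{2\pi\mathrm i\langle k,h\rangle}d\mu_x(h)\Big|^2\le\Ex\,e^{2\pi\mathrm i\langle k,h-h'\rangle}
=\int e^{2\pi\mathrm i\tau\langle k,w\rangle}\,d\mathcal D(\tau)
\]
for almost every $w\in E_i(x)$. Average over $w=Re_i(x)$ with $0<R<R_0$, and let $R_0\to\infty$. The right side tends to $\mathcal D(\{0\})=0$. So $\mu_x$ is Haar measure.
\end{proof}

\section{Atomic Fibres}\label{sec:atomic}

In this section $\mu$ is as in Theorem~\ref{main1}, and almost every $\mu_x$ is the uniform measure on a set $\Theta(x)$ of $N$ points. Thus $\Theta$ is $P$-equivariant. Let $\tilde\Theta(x)\subset V_x$ be its periodic lift. We fix $\delta,\varepsilon,c,\Omega$ as in Corollary~\ref{cor:repel}.

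\begin{lem}\label{lem:Gequi}
The family $\Theta$ is $G$-equivariant.
\end{lem}

\begin{proof}
Fix $b\in(0,1)$ and put $\Theta'(x)=\bar u_b\Theta(\bar u_{-b}x)$. For $s\in[0,1]$ we can write $a_tu_s\bar u_b=\bar u_{b'}p$, with $p\in P$ and $0<b'\le e^{-2t}$. With $y=p\bar u_{-b}x$, we have
\[
a_tu_s\Theta'(x)=\bar u_{b'}\Theta(y),\qquad a_tu_s\Theta(x)=\Theta(\bar u_{b'}y).
\]
By continuity in measure, the Hausdorff distance between these sets tends to $0$ in measure as $t\to\infty$, uniformly in $s$.

So there is a sequence $L\to\infty$ along which, for almost every $x$, this distance is eventually less than $\varepsilon$ for at least half of the pairs $(t,s)\in[0,L]\times[0,1]$. Let $h'\in\Theta'(x)$. For some $h\in\Theta(x)$, the point $q=(x,h-h')$ then satisfies $m_{L,q}\{|\cdot|<\varepsilon\}\ge1/(2N)$ for arbitrarily large $L$. By \eqref{eq:birk} and Corollary~\ref{cor:repel}, $h=h'$. Thus $\Theta'=\Theta$ almost everywhere. Finally, $P$ and these $\bar u_b$ generate $G$.
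\end{proof}

By \cite[Prop.~B.5]{Zimmer}, we may assume that $\Theta$ is strictly equivariant on a conull $G$-invariant set. We extend $\Theta$ to surfaces of arbitrary area by invariance under scaling. It is then $\mathrm{GL}_2^+(\R)$-equivariant.

\begin{lem}\label{lem:unstable}
There is a conull set $M_0\subset M$ with the following property. Suppose that $y,y'\in M_0$ are joined by a segment which is straight in period coordinates and along which $\operatorname{Im}\omega$ is constant. Identify $V_y$ and $V_{y'}$ along the segment. Then
\[
\langle\tilde\Theta(y),\operatorname{Im}\omega\rangle=\langle\tilde\Theta(y'),\operatorname{Im}\omega\rangle
\]
as subsets of $\R$.
\end{lem}

\begin{proof}
Let $K\subset M$ be a compact set with $\nu(K)>7/8$ on which $\Theta$ is continuous. By \eqref{eq:birk} and Egorov's theorem, there are $L_1$ and a set $M_1$ with $\nu(M_1)>1/2$ such that
\[
m_{L,x}(\Omega^c)\le2\delta,\qquad m_{L,x}(K^c)\le1/4\qquad(x\in M_1,\ L\ge L_1).
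\]
Let $d(x)$ be the least distance between distinct points of $\tilde\Theta(x)$. The function $\log d$ is $1$-Lipschitz along $A$-orbits, so $\log d(a_{-t}x)=o(t)$ almost everywhere by Birkhoff's theorem. Let $M_0$ consist of the points in the domain of $\Theta$ which have this property, are Oseledets regular for $W$, and whose backward orbit visits $M_1$ with frequency $\nu(M_1)$.

Let $v\in W_y$ be the direction of the segment. Both endpoints have area one, so $v\in\R\operatorname{Im}\omega+\pr^{-1}(V_2)$. Hence $\|a_{-t}v\|\le e^{(\lambda+o(1))t}$. Put $\kappa=(1-\lambda)/4$. For $(r,s)\in[0,\kappa t]\times[0,1]$ and $g=a_ru_sa_{-t}$, the image of the segment under $g$ has direction $e^{r-t}gv$, and
\[
e^{r-t}\|gv\|\le2e^{(2\kappa-1+\lambda+o(1))t}\longrightarrow0 .
\]

Call $t$ good if both $a_{-t}y$ and $a_{-t}y'$ lie in $M_1$. For large good $t$, both $gy$ and $gy'$ lie in $K$ for at least half of the pairs $(r,s)$. For these pairs, uniform continuity on $K$ shows that $g\Theta(y)$ and $g\Theta(y')$, viewed in the fibre over $gy$, are at Hausdorff distance less than $\varepsilon$. Fix $z'\in\tilde\Theta(y')$. By the pigeonhole principle and Corollary~\ref{cor:repel}, applied over $a_{-t}y$ with $L=\kappa t$,
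\[
\min_{z\in\tilde\Theta(y)}\|a_{-t}(z-z')\|\le e^{-c\kappa t}\qquad\text{for all large good }t.
\]
Here and below the norms are taken along the orbit of $y$.

Since $\nu(M_1)>1/2$, every $t$ is within $o(t)$ of a good time. By \eqref{eq:lip}, the minimum is therefore at most $e^{-c\kappa t/2}$ for all large $t$. Let $z_n$ attain it at the integer time $n$. For large $n$,
\[
\|a_{-n}(z_{n+1}-z_n)\|\le(1+e)e^{-c\kappa n/2}<d(a_{-n}y).
\]
So $z_n$ is eventually a constant $z$, and $\|a_{-n}(z-z')\|\to0$. The vector $\operatorname{Im}\omega$ is also contracted by $a_{-n}$, and the intersection form is invariant. Hence $\langle z-z',\operatorname{Im}\omega\rangle=0$. This proves one inclusion, and the other follows by symmetry.
\end{proof}

The next lemma is a measurable form of the linearity test of Blum, Luby and Rubinfeld \cite{BLR}.

\begin{lem}\label{lem:linear}
Let $f_1,f_2,f_3$ be measurable functions on $\R^d$, and let $B\subset\R^d$ be measurable. Suppose that $f_3(\eta+\eta')=f_1(\eta)+f_2(\eta')$ on a set $Q\subset B\times\R^d$ of positive measure. Then $f_1$ agrees with an affine function on a subset of $B$ of positive measure.
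\end{lem}

\begin{proof}
Let $\tau>0$ be small in terms of $d$. After translating and rescaling near a density point, we may assume that $Q$ contains all but a fraction $\tau$ of $[-4,4]^{2d}$.

Let $b\in[-2,2]^d$. For all but a fraction $O(\tau)$ of the pairs $(\eta,\eta')\in[-2,2]^{2d}$, both $(\eta+b,\eta')$ and $(\eta,\eta'+b)$ lie in $Q$. For these pairs, $f_1(\eta+b)-f_1(\eta)=f_2(\eta'+b)-f_2(\eta')$. So there is a unique number $\phi(b)$ such that
\[
f_1(\eta+b)-f_1(\eta)=\phi(b)
\]
for all but a fraction $O(\tau)$ of $\eta\in[-2,2]^d$.

The function $\phi$ is measurable. Testing at a common good $\eta\in[-1,1]^d$ gives $\phi(b+b')=\phi(b)+\phi(b')$ for $b,b'\in[-1,1]^d$. So $\phi$ is linear on this cube. By Fubini's theorem there is $\eta\in[-1,1]^d$ such that $f_1(\eta+b)=f_1(\eta)+\phi(b)$ and $\eta+b\in B$ for most $b\in[-1,1]^d$.
\end{proof}

\begin{prop}\label{prop:constant}
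In some period chart, with $V$ trivialised by the flat connection, there is a vector $z_0$ which lies in $\tilde\Theta(\omega)$ for a set of $\omega$ of positive measure.
\end{prop}

\begin{proof}
Take a small convex chart $O_1\times O_2\subset W\times W$ in the space of surfaces of arbitrary area. Write $\omega=(\zeta,\eta)$ for its real and imaginary parts, and $\sspan\omega=\R\zeta+\R\eta$. We regard $V$ as a subspace of $W^*$, by setting $z(\eta)=\langle z,\pr\,\eta\rangle$. Choose $z_\omega\in\tilde\Theta(\omega)$ measurably.

\medskip\noindent
{\bf Step 1: there is $\phi_0\in W^*$ such that $z_\omega=\phi_0$ on $\sspan\omega$, for a set of $\omega$ of positive measure.}
Normalise the area by rescaling $\zeta$, and apply Lemma~\ref{lem:unstable}. It shows that the countable set $\{z(\eta):z\in\tilde\Theta(\zeta,\eta)\}$ is almost everywhere independent of $\zeta$. Enumerate it by measurable functions $F_n(\eta)$. By $\mathrm{GL}_2^+(\R)$-equivariance, $z_\omega\in\tilde\Theta(\zeta,a\zeta+b\eta)$ for $(a,b)$ near $(0,1)$. Hence there are a function $F=F_n$ and a set of $\omega$ of positive measure for which
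\[
Q_\omega=\{\xi\in O_2\cap\sspan\omega:\ F(\xi)=z_\omega(\xi)\}
\]
has positive area.

Only countably many affine functions agree with $F$ on a set of positive measure. Let $R$ be the union of these sets of agreement. Suppose that $Q_\omega\setminus R$ has positive area for a set of $\omega$ of positive measure. Choosing three points of $Q_\omega\setminus R$ and using Fubini's theorem, we get
\[
F(a\xi+b\xi')=aF(\xi)+bF(\xi'),\qquad\xi\in O_2\setminus R,
\]
on a set of $(\xi,\xi',a,b)$ of positive measure. Fix suitable $a,b\ne0$ and apply Lemma~\ref{lem:linear} in the variables $a\xi$ and $b\xi'$. Then $F$ is affine on a subset of $O_2\setminus R$ of positive measure, contradicting the definition of $R$.

So there is an affine function $\phi_0$ which, for a set of $\omega$ of positive measure, agrees with $z_\omega$ on a subset of $\sspan\omega$ of positive area. It then agrees with $z_\omega$ on the whole plane. In particular $\phi_0(0)=0$.

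\medskip\noindent
{\bf Step 2: for almost all of these $\omega$, we have $z_\omega=\phi_0$.}
In any chart, and for $\phi\in W^*$, let $B_\phi$ be the set of $\omega$ such that $\phi$ agrees on $\sspan\omega$ with some element of $\tilde\Theta(\omega)$. Define
\[
\Xi(\omega)=\big\{\phi-z:\ z\in\tilde\Theta(\omega),\ \ \phi=z\text{ on }\sspan\omega,\ \ \omega\text{ is a density point of }B_\phi\big\}.
\]
This subset of $W^*$ does not depend on the chart. It is $\mathrm{GL}_2^+(\R)$-equivariant, since the group acts linearly in period coordinates and preserves $\sspan\omega$.

Two distinct functionals agree on $\sspan\omega$ only for a null set of $\omega$. Enumerating $\tilde\Theta$ by countably many measurable sections, we see that only countably many $B_\phi$ in each chart have positive measure. So $\Xi$ is measurable, and for almost every $\omega$ each $z$ is paired with at most one $\phi$. If $z$ is paired with $\phi$ and $k\in V_\Z$, then $z+k$ is paired with $\phi+k$. Thus $\Xi(\omega)$ has at most $N$ elements.

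By (H2), $\Xi(\omega)\subset\{0\}$ almost everywhere. For almost every $\omega$ found in Step 1 we have $\phi_0-z_\omega\in\Xi(\omega)$. So $z_0=\phi_0$ is the required vector.
\end{proof}

\section{Final Proof I}\label{sec:finalI}

\begin{proof}[Proof of Theorem~\ref{main1}]
The function $(x,h)\mapsto\mu_x(\{h\})$ is $P$-invariant, hence constant. If it vanishes, then $\mu=m_\X$ by Proposition~\ref{prop:haar}.

Otherwise almost every $\mu_x$ is uniform on $N$ points. Proposition~\ref{prop:constant} gives a vector $z_0$ and a set $B$, relatively compact in a chart of $M$, such that $B\times\{z_0+V_\Z\}$ has positive $\mu$-measure. By Poincar\'e recurrence, some point of this set with Oseledets regular base returns to it along sequences of times tending to $+\infty$ and to $-\infty$. In the chart, each return acts by an integer matrix $\gamma$ with
\[
(\gamma-1)z_0\in V_\Z .
\]
A vector fixed by all these $\gamma$ has bounded norm along both sequences. Since no exponent on $V$ vanishes, such a vector is zero. So the integer matrices $\gamma-1$ have no common kernel, and $z_0$ is rational.

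By ergodicity, $\mu$ is carried by one torsion component $C$. It projects to $\nu$, so it is absolutely continuous with respect to $\nu_C$. As $\nu_C$ is ergodic, $\mu=\nu_C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
The measure $m_\X$ has the stated properties. Let $\mu$ be any such measure. Since $\nu$ is ergodic, almost every ergodic component of $\mu$ projects to $\nu$. Almost every component also gives no mass to torsion points, so it equals $m_\X$ by Theorem~\ref{main1}.
\end{proof}

\section{Final Proof II}\label{sec:finalII}

We use the following law of large numbers, which goes back to \cite{CE}.

\begin{lem}\label{lem:LLN}
Let $\varphi$ be a bounded continuous function on an invariant subset of $\X$ containing $q$, uniformly Lipschitz along $U$-orbits. Let $b\in\R$. Then for almost every $s\in[0,1]$,
\[
\frac1L\int_0^L\big(\varphi(u_ba_tu_sq)-\varphi(a_tu_sq)\big)\,dt\longrightarrow0 .
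\]
\end{lem}

\begin{proof}
The integrand is $f_t(s)=\varphi(a_tu_{s+e^{-2t}b}q)-\varphi(a_tu_sq)$. It is bounded and $O(e^{2t})$-Lipschitz, and its integral over any interval is $O(e^{-2t})$. Integration by parts gives $\int_0^1f_tf_{t'}\,ds=O(e^{-2|t-t'|})$. So the average in the statement has squared $L^2$ norm $O(1/L)$. Apply the Borel--Cantelli lemma along $L=n^2$, and use boundedness to pass to all $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
For $|\theta|<\pi/2$ we have $r_\theta=\bar u_{\tan\theta}\,a_{\log\cos\theta}\,u_{-\tan\theta}$. So the forward orbits of $r_\theta q$ and $u_{-\tan\theta}q$ have the same limit measures. Replacing $q$ by translates under $G$, it therefore suffices to treat $u_sq$ with $s\in[0,1]$.

Apply Lemma~\ref{lem:LLN} to a countable dense set of functions in $C_c^\infty(\X)$ and to all rational $b$. For almost every $s$, every limit $\mu$ of the measures $L^{-1}\int_0^L\delta_{a_tu_sq}\,dt$ is then $P$-invariant. The fibres of $\X\to\mathcal H$ are compact, so by Theorem~\ref{thm:CE} the measure $\mu$ is a probability measure lying over the Masur--Veech measure of $\mathcal H$. Hence $\pi_*\mu$ is absolutely continuous, and $\pi_*\mu=\nu$ by ergodicity. If $q$ lies in a torsion component $C$, the same reasoning gives $\mu=\nu_C$.

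Suppose that $q$ is not torsion. Fix $n\ge1$ and a rational $\delta>0$, and take $\psi,\varepsilon,\Omega$ from Proposition~\ref{prop:drift}. The point $q'=(x,nh)$ is not in the zero section. Since $\Phi\ge0$,
\[
\liminf_{L\to\infty}\frac1L\int_0^L\psi(a_tu_sq')\,dt\ge0 .
\]
By Lemma~\ref{lem:LLN} and dominated convergence, for almost every $s$ the same holds with $\int_0^1\psi\circ u_b\,db$ in place of $\psi$. Since $\Omega$ is open, the orbit of $u_sx$ visits $\Omega^c$ with upper frequency at most $\delta$. By \eqref{eq:drift}, the orbit of $u_sq'$ therefore visits the open set $\{|\cdot|<\varepsilon\}$ with upper frequency at most $6\delta/\lambda$. Thus $\mu(\X[n])\le6\delta/\lambda$.

As $n$ and $\delta$ are arbitrary, $\mu$ gives no mass to torsion points. By Corollary~\ref{cor:measure}, $\mu=m_\X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closure}]
The first assertion follows from Theorem~\ref{main2}, since $m_\X$ has full support. By the same theorem, every point of $Y\cap\pi^{-1}(M')$ lies in a torsion component contained in $Y$. It remains to show that $Y$ contains only finitely many torsion components.

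Suppose it contains infinitely many distinct components $C_j$, and let $\mu$ be a limit of the measures $\nu_{C_j}$. Then $\mu$ is $P$-invariant, is carried by $Y$, and projects to $\nu$. Fix $n$ and $\delta$. For large $j$, the image $\mu_j$ of $\nu_{C_j}$ under multiplication by $n$ gives no mass to $\X[1]$. As $\Phi\ge0$, Birkhoff's theorem gives $\int\psi\,d\mu_j\ge0$. Integrating \eqref{eq:drift}, we get $\mu_j\{|\cdot|<\varepsilon\}\le6\delta/\lambda$. Hence $\mu(\X[n])=0$ for every $n$. By Corollary~\ref{cor:measure}, $\mu=m_\X$, so $Y=\X$. This is a contradiction.
\end{proof}

\end{document}
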